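# Determinants of Sparse Random Matrices: Gaussian Fluctuations Down to the Invertibility Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit law of the determinant of an $n\times n$ matrix with independent Bernoulli$(p)$ entries, for every $p\le \frac12$ at which the matrix is invertible with high probability. The logarithm of its absolute value is asymptotically normal on the scale $(\frac12\log n+\frac1{4p})^{1/2}$. The classical logarithmic law therefore changes form at $p\asymp 1/\log n$, and below this density the number of ones drives the fluctuations. We prove a corresponding theorem for the adjacency matrix of the Erdős–Rényi graph, from the connectivity threshold up to $p=n^{-\varepsilon}$. We also extend the central limit theorem for its bulk eigenvalues from polynomial to logarithmic degrees. The proofs carry a device from the study of Ising models on random graphs over to determinants: after division by an explicit exponential of the edge count, what remains fluctuates on a smaller scale.

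## 1. Introduction

The determinant is one of the oldest statistics of a random matrix. If $M_n$ is an $n\times n$ matrix with independent entries of mean zero and variance one, the *logarithmic law* states that
$$\frac{\log|\det M_n|-\frac12\log (n-1)!}{\sqrt{\frac12\log n}}\xrightarrow{D}\mathcal N(0,1).\tag{1.1}$$
For general entries this goes back to Girko [8]. Nguyen and Vu [18] gave a complete proof under a subexponential tail condition, which Bao, Pan and Zhou [2] weakened to bounded fourth moments. The analogue for Wigner matrices is due to Tao and Vu [22] and Bourgade and Mody [5].

A standardized Bernoulli$(p)$ variable has fourth moment of order $1/p$, so these theorems do not apply when $p\to0$. This leaves open the law of the determinant of a sparse random matrix. We resolve the problem for independent Bernoulli entries at all densities $p\le\frac12$ above the invertibility threshold.

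### 1.1. Sparse Bernoulli Matrices and Erdős–Rényi Graphs

**Definition 1.1.** Given $p=p_n$, let $B$ be an $n\times n$ matrix with independent Bernoulli$(p)$ entries. Let $A$ be the adjacency matrix of the Erdős–Rényi graph $\mathbb G(n,p)$.

The question of when these matrices are invertible is well understood. Following work of Costello and Vu [6], Basak and Rudelson [3] showed that for $p\le\frac12$ both are invertible with high probability exactly when $np-\log n\to\infty$. To the best of our knowledge, no limit law for $\det B$ or $\det A$ was known for any sequence $p\to0$ in this range.

### 1.2. Summary of Results

- *Independent Entries*: Whenever $p\le\frac12$ and $np-\log n\to\infty$, the variable $\log|\det B|$ is asymptotically normal with asymptotic variance $\frac12\log n+\frac1{4p}$ (Section 2.2). The lower bound on $p$ is best possible.

- *Adjacency Matrices*: If also $p\le n^{-\varepsilon}$, then $\log|\det A|$ is asymptotically normal with asymptotic variance $\frac1{2p}$. To leading order, its fluctuation is a linear function of the number of edges (Section 2.3).

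- *Bulk Eigenvalues*: Bulk eigenvalues of $A$ away from zero have Gaussian fluctuations already when $np\ge\log n$ (Section 2.3). This was known for $np\ge n^{\varepsilon}$ [11].

The guiding idea is taken from the work of Mukherjee, Bhowal, Chatterjee and Bhattacharya [17, Section 5.2 and Appendix A] on Ising models on inhomogeneous random graphs. They split the random partition function into an explicit exponential of edge counts and a *modified partition function*. They show that the second factor fluctuates less than the first, so that the limit law comes from a sum of independent variables.

We split the determinant in the same way (Section 3). In [17] the modified partition function is controlled by its second moment. Here we bound the variance of the logarithm of the modified determinant, using the ratio of two determinants that differ by one row or vertex.

### 1.3. Related Work

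The factorization in [17] builds on Kabluchko, Löwe and Schubert [16]. Removing the edge count from a random partition function goes back at least to Janson [15].

For sparse matrices, Gaussian fluctuations of smooth linear eigenvalue statistics were proved by Shcherbina and Tirozzi [21]. For polynomially growing degrees, Huang, Landon and Yau [14] identified the effect of the edge count on extreme eigenvalues. He [11] did so for bulk eigenvalues, and his paper is the closest to ours. Proofs of the sparse circular law, such as [19], give shifted log-determinants up to an error $o(n)$. Heiny and Parolya [13] treat determinants of rectangular correlation matrices built from a fixed heavy-tailed distribution.

Several of our tools are borrowed.

- The row-by-row martingale in Appendix C.1 is Girko's, as developed in [2, 18].
- Proposition A.2 is a weak local law in the spirit of He, Knowles and Marcozzi [12]. It uses a multiplicative induction on scales as in [4], and it tolerates exceptional vertices as in Alt, Ducatez and Knowles [1]. We prove it in full because we need it at the threshold, at the origin of the spectrum, and for rectangular matrices.
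- Lemma D.1 uses the Fourier approach to small ball probabilities of Esseen and Halász [10].

### 1.4. Asymptotic Notations

We write $a_n\lesssim b_n$ for $a_n=O(b_n)$, $a_n\ll b_n$ for $a_n=o(b_n)$, and $a_n\asymp b_n$ if $a_n\lesssim b_n\lesssim a_n$. Positive constants $c,C$ may change from line to line, and $n$ is always assumed large. "With high probability" means with probability tending to one. For complex $X$, $\operatorname{Var}X=\mathbb E|X-\mathbb EX|^2$. The symbols $\|\cdot\|$, $\|\cdot\|_F$ and $\preceq$ denote the Euclidean or operator norm, the Frobenius norm, and the positive semidefinite order.

## 2. The Law of the Determinant

### 2.1. Preliminaries

Put
$$q=1-p,\qquad d=np,\qquad D=npq,\qquad \sigma^2=\frac12\log n+\frac1{4p}.$$
Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $A/\sqrt D$. Let $X_A$ be the number of edges of $\mathbb G(n,p)$ minus its mean. Write $\rho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$ for the semicircle density. Its Stieltjes transform $m(z)$ is the root of $m^2+zm+1=0$ in the upper half-plane.

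**Assumption 1.** $p\le\frac12$ and $np-\log n\to\infty$.

Besides standard inequalities and limit theorems, we use two published results.

**(I) Least singular value** [3, Theorem 1.1]. Under Assumption 1, with high probability the least singular values of $A$ and $B$ are at least $n^{-2}$.

**(II) Local semicircle law** ([7, Theorem 2.8]; see [11] for a formulation allowing a zero diagonal). Fix $\epsilon,\delta>0$ and let $n^{-1+\epsilon}\le p\le n^{-\epsilon}$. Let $s_0$ be the Stieltjes transform of the empirical spectral measure of $(A-\mathbb EA)/\sqrt D$. With high probability, for all $|E|\le1$ and $n^{-1+\epsilon}\le\eta\le1$,
$$|s_0(E+i\eta)-m(E+i\eta)|\le n^{\delta}\Big(\frac1d+\frac1{n\eta}\Big).$$

Result (II) is used only in Theorem 2.2, and only when $d>n^{1/4}$.

### 2.2. Matrices with Independent Entries

**Theorem 2.1.** *Suppose Assumption 1 holds, and let $\mu_n$ be a median of $\log|\det B|$. Then*
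$$\frac{\log|\det B|-\mu_n}{\sqrt{\frac12\log n+\frac1{4p}}}\xrightarrow{D}\mathcal N(0,1).$$
*Moreover, $\mu_n=\frac n2\log(D/e)+o(n)$.*

The proof is in Appendices C.1 and C.4. The two terms of the variance have different origins. The first $n-o(n)$ rows contribute $\frac1{4p}$ through the number of ones they contain. The remaining rows contribute $\frac12\log n$, because each is projected onto a subspace of small dimension.

**Example 1.** There are three regimes.

- If $p\log n\to\infty$, the asymptotic variance is $\frac12\log n$, as in (1.1).
- If $p\log n\to a\in(0,\infty)$, it is $(\frac12+\frac1{4a})\log n$.
- If $p\log n\to0$, it is $\frac1{4p}$. For instance, at $p=2\log n/n$ the fluctuations have size $\sqrt{n/(8\log n)}$.

**Remark 1.** If $np-\log n$ does not tend to infinity, then along a subsequence $B$ has a zero row with probability bounded away from zero. So the lower bound in Assumption 1 is necessary. We do not obtain a formula for $\mu_n$ that is accurate to the scale of the fluctuations. The central limit theorem for the matching number in [9] has the same feature.

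### 2.3. Adjacency Matrices

**Theorem 2.2.** *Suppose Assumption 1 holds and $p\le n^{-\varepsilon}$ for a fixed $\varepsilon>0$. Let $\mu_n'$ be a median of $\log|\det A|$. Then*
$$\log|\det A|=\mu_n'+\frac{X_A}{np}+o_P(p^{-1/2}),$$
*and hence $\sqrt{2p}\,(\log|\det A|-\mu_n')\xrightarrow{D}\mathcal N(0,1)$. Moreover, $\mu_n'=\frac n2\log(D/e)+o(n)$.*

The imaginary part of the log-determinant counts eigenvalues, which leads to the next result.

**Theorem 2.3.** *Suppose $\log n\le np\le n^{1/4}$ and $j/n\to\int_{-2}^{\gamma}\rho$ for some $\gamma\in(-2,2)$. Then there are deterministic $E_n\to\gamma$ such that*
$$\lambda_j=E_n+\frac{\gamma X_A}{n^2p}+o_P\Big(\frac1{n\sqrt p}\Big).$$
*In particular, $n\sqrt{2p}\,(\lambda_j-E_n)\xrightarrow{D}\mathcal N(0,\gamma^2)$.*

The proofs are in Appendices C.2–C.4. Together with [11], Theorem 2.3 gives Gaussian fluctuations for $\gamma\ne0$ throughout $\log n\le np\le n^{1-\varepsilon}$.

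**Remark 2.** Unlike Theorem 2.1, Theorem 2.2 does not cover the nearly dense range $p=n^{-o(1)}$.

## 3. Fluctuations of the Modified Determinant

All three theorems rest on one variance bound. Set
$$\ell_*=\lfloor n\sigma^{-7/4}\rfloor .$$
For $\log n\le d\le n/2$ we have $n^{1/8}\ll\ell_*\ll n$. Let $B_{[k]}$ denote $B$ with its last $k$ rows deleted, and let $X_B$ be the number of ones in $B_{[\ell_*]}$ minus its mean. Define
$$\Theta_A=\frac{q-p}{D}X_A,\qquad \Theta_B=\frac{q-p}{D}X_B,\qquad L(z)=\sum_{i}\log(\lambda_i-z),$$
where $\operatorname{Im}z>0$ and the logarithm is the principal branch.

**Theorem 3.1.** *Suppose $\log n\le np\le n/2$.*

*(1) (Independent entries)*
$$\operatorname{Var}\Big[\log\det\big(B_{[\ell_*]}B_{[\ell_*]}^\top+n^{-6}I\big)-\Theta_B\Big]\ll\sigma^2 .$$

*(2) (Adjacency matrix) Fix $\kappa>0$. Uniformly for $z=E+i\ell_*/n$ with $|E|\le2-\kappa$,*
$$\operatorname{Var}\big[L(z)+m(z)^2\,\Theta_A\big]\ll\sigma^2 .$$

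The proof is in Appendix A. The quantities in brackets are the logarithms of the modified determinants. The scale $\ell_*$ balances two errors. The Efron–Stein inequality loses $n/\ell_*$ in the variance, which must be $o(\sigma^2)$. Returning to the actual determinant costs $\ell_*/d$ in the logarithm, which must be $o(\sigma)$.

## Appendix A. Proof of Theorem 3.1

Throughout the appendices, $\log n\le d\le n/2$. We often use $n/d\le4\sigma^2$. For a scale $\ell\in[n^{1/10},2n]$, define
$$b_n=\begin{cases}n^{1/20}& d\le\log^2n,\\ 0& d>\log^2n,\end{cases}\qquad r_\ell=\begin{cases}n^{-c}& d\le\log^2n,\\ n^{-2}& p^2\ell\ge\log^2n,\\ \ell^{-1}&\text{otherwise.}\end{cases}$$
The number $b_n$ will count exceptional vertices, and $r_\ell$ will bound failure probabilities. The constant $c>0$ in $r_\ell$ may decrease from line to line and may depend on any fixed parameter. Note that $r_\ell$ is nonincreasing in $\ell$, and that $e^{-c'd}+e^{-c'\log^2n}\lesssim r_\ell$ for each fixed $c'>0$.

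We have
$$n\big(d^{-2}+\ell^{-1}+r_\ell\log^3n\big)\ll\sigma^2\qquad\text{whenever }\ell\asymp\ell_* .\tag{A.1}$$
Only the last term needs comment. If $d\le\log^2n$, then $\sigma^2\ge n/(4\log^2n)$. The case $r_\ell=n^{-2}$ is trivial. In the third case $p^2\ell<\log^2n$, which together with $p\ge1/(4\sigma^2)$ forces $\sigma\ge n^{1/6}$. Then $\sigma^{7/4}\log^3n\ll\sigma^2$.

### A.1. Quadratic Forms and a Weak Local Law

Let $n'\le n$ with $n'=n-o(n)$. Call a complex symmetric $n'\times n'$ matrix $\Gamma$ *$K$-regular at scale $\ell$* if:

- (Q1) $\|\Gamma\|\le Kn/\ell$ and $\|\Gamma\|_F^2\le Kn^2/\ell$;
- (Q2) $\sum_u(|\Gamma_{uu}|-K)_+\le K(b_n+1)n/\ell$;
- (Q3) $\|\Gamma\mathbf 1\|^2\le Kn^2/(p\ell)$ and $|\mathbf 1^\top\Gamma\mathbf 1|\le Kn/(p\sqrt\ell)$.

For a vector $x$ of $n'$ independent Bernoulli$(p)$ variables, put
$$\bar x=x-p\mathbf 1,\qquad \theta(x)=\frac{q-p}D\sum_u\bar x_u .$$

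**Lemma A.1.** *Fix $K\ge1$ and $\epsilon>0$. Let $\Gamma$ be deterministic and $K$-regular at scale $\ell$. Put $Y=x^\top\Gamma x/D$ and $\tau=n^{-1}\operatorname{tr}\Gamma$.*

*(1) $\mathbb P(|Y-\tau|>\epsilon)\lesssim r_\ell$.*

*(2) Let $|w|\le K$, and suppose $n^{-1}\sum_u|\Gamma_{uu}-w|\le\epsilon\le\frac1{8K}$. Let $\phi$ be a function that is holomorphic and bounded by $K$ on the disc of radius $1/K$ about $w$. Suppose $|\phi(Y)|\le K\log n$ for every value of $x$. Then*
$$\operatorname{Var}\big[\phi(Y)-w\phi'(w)\theta(x)\big]\le C_K\big(\epsilon d^{-1}+d^{-2}+\ell^{-1}+r_\ell\log^2n\big).$$

The lemma is proved in Appendix D.1. We apply it to resolvents in two models.

- In the *symmetric model*, $H=A/\sqrt D$ and $V_1=V_2=[n]$.
- In the *bipartite model* with $0\le k\le2\ell_*$, $\sqrt D\,H$ is the adjacency matrix of the bipartite graph with biadjacency matrix $B_{[k]}$. Here $V_1$ is the set of rows and $V_2$ is the set of columns.

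For $z=E+i\eta$, let $\ell=n\eta$ and $G=(H-z)^{-1}$. Let $H^{(v)}$ and $G^{(v)}$ be the corresponding matrices after deleting the vertex $v$. For $v\in V_j$, let $x^v$ be the vector of edge indicators from $v$ to $V_{3-j}\setminus\{v\}$. Let $\Gamma^v$ be the block of $G^{(v)}$ indexed by this set. Then $x^v$ and $\Gamma^v$ are independent, and Schur's formula gives
$$\frac{\det(H-z)}{\det(H^{(v)}-z)}=\frac1{G_{vv}}=-z-Y_v,\qquad Y_v=\frac{(x^v)^\top\Gamma^vx^v}{D}.\tag{A.2}$$
The Ward identity $\sum_u|G_{uv}|^2=\eta^{-1}\operatorname{Im}G_{vv}$ and the formula $G^{(v)}_{uu}=G_{uu}-G_{uv}^2/G_{vv}$ give
$$\sum_{u\ne v}\big|G^{(v)}_{uu}-G_{uu}\big|\le\frac n\ell .\tag{A.3}$$
Let $\mathcal D$ be the event that every degree is within $\sqrt d\log^2n$ of its mean. By Bernstein's inequality, $\mathbb P(\mathcal D^c)\le e^{-c\log^2n}$.

Fix $\kappa\in(0,1]$. Call $z$ *admissible* if $n^{1/10}\le\ell\le2n$ and the following holds.

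- In the symmetric model, $|E|\le2-\kappa$. We then put $m_1=m_2=m(z)$.
- In the bipartite model, $E=0$ and $\ell\ge\kappa k$. We then put $m_j=ig_j$, where $g_1,g_2>0$ solve
$$g_1(\eta+g_2)=1,\qquad g_2=g_1+k/\ell .\tag{A.4}$$

Note that $g_1\le1$. In both models, $|m_j|$ and $1/\operatorname{Im}m_j$ are bounded in terms of $\kappa$.

**Proposition A.2.** *There is $K=K(\kappa)$ with the following property. For each fixed $\epsilon>0$, uniformly in $k$ and in admissible $z$, outside an event of probability $O(r_\ell\log n)$:*

*(a) at most $b_n$ vertices have $|G_{vv}|>K$;*

*(b) $n^{-1}\sum_{v\in V_j}|G_{vv}-m_j|\le\epsilon$ for $j=1,2$;*

*(c) every $\Gamma^v$ is $K$-regular at scale $\ell$.*

The proposition is proved in Appendix B.

### A.2. Proof of Theorem 3.1 (1)

For $t>0$, put $P_k(t)=t(B_{[k]}^\top B_{[k]}+t)^{-1}$. Let $\Pi_k$ be the orthogonal projection onto $\ker B_{[k]}$. The matrix $P_k(t)$ increases with $t$, and in the bipartite model
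$$\Pi_k\preceq P_k(t)\preceq I,\qquad P_k(D\eta^2)=\eta\operatorname{Im}G(i\eta)\big|_{V_2\times V_2}.\tag{A.5}$$

Take $t=n^{-6}$ and $k=\ell_*+1$, and let $x$ be the last row of $B_{[\ell_*]}$. Put $\Gamma=\frac nkP_k(t)$ and $Y=x^\top\Gamma x/D$. By Schur's formula,
$$\log\frac{\det(B_{[\ell_*]}B_{[\ell_*]}^\top+t)}{\det(B_{[k]}B_{[k]}^\top+t)}=\log\big(t+x^\top P_k(t)x\big)=\log(pqk)+\phi(Y),$$
where $\phi(y)=\log(y+\frac t{pqk})$. We always have $|\phi(Y)|\lesssim\log n$, and $\phi'(1)=1+O(n^{-5})$. We now check the hypotheses of Lemma A.1 (2) with $w=1$.

*Regularity.* By (A.5), for every admissible $\ell=n\eta$,
$$0\le\Gamma_{uu}\le\frac\ell k\operatorname{Im}G_{uu}(i\eta).\tag{A.6}$$
Apply Proposition A.2 (a) with $\kappa=1$ and $\ell=k$. Since $\|\Gamma\|\le n/k$, we obtain (Q2) at scale $k$, and hence $\operatorname{tr}\Gamma\lesssim n$. Then $\|\Gamma\|_F^2\le\frac nk\operatorname{tr}\Gamma$ gives (Q1).

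On $\mathcal D$ we have $B_{[k]}^\top\mathbf 1=(n-k)p\mathbf 1+\zeta$ with $\|\zeta\|\le\sqrt{nd}\log^2n$. Since $\|P_k(t)^{1/2}B_{[k]}^\top\|\le\sqrt t$,
$$(n-k)p\,\|P_k(t)^{1/2}\mathbf 1\|\le\sqrt{tn}+\|\zeta\| .$$
Thus $\mathbf 1^\top\Gamma\mathbf 1\lesssim n\log^4n/(pk)$. Together with $\|\Gamma\mathbf 1\|^2\le\frac nk\mathbf 1^\top\Gamma\mathbf 1$, this gives (Q3). The regularity constant obtained here is absolute.

*Flatness of the diagonal.* Fix a small $\kappa>0$, and apply Proposition A.2 (b) with $\ell=\kappa k$ and $\epsilon=1$. By (A.4), $\kappa g_2=1+\kappa g_1\le1+\kappa$. So (A.6) gives $\sum_u(\Gamma_{uu}-1)_+\le2\kappa n$. Also $\operatorname{tr}\Gamma\ge\frac nk\operatorname{tr}\Pi_k\ge n$. Hence $\sum_u|\Gamma_{uu}-1|\le4\kappa n$.

These properties depend only on $B_{[k]}$, and they fail with probability $O(r_{\kappa k}\log n)$. When they fail, the conditional variance of $\phi(Y)-\theta(x)$ is $O(\log^2n)$. Now $\Theta_B$ is the sum of $\theta$ over the rows of $B_{[\ell_*]}$. The Efron–Stein inequality over these exchangeable rows, Lemma A.1 (2) and (A.1) therefore bound the variance in Theorem 3.1 (1) by
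$$n\,\mathbb E\operatorname{Var}\big[\phi(Y)-\theta(x)\mid B_{[k]}\big]\le C\kappa\frac nd+o(\sigma^2)\le4C\kappa\sigma^2+o(\sigma^2).$$
Here $C$ is absolute and $\kappa$ is arbitrarily small. $\square$

### A.3. Proof of Theorem 3.1 (2)

For any function $f$ of $A$,
$$\operatorname{Var}f\le\sum_v\mathbb E\operatorname{Var}\big[f\mid H^{(v)}\big].$$
To see this, apply the Efron–Stein inequality to the independent blocks $(A_{uv})_{u<v}$, indexed by $v$. Conditioning on less can only increase the expected conditional variance.

Let $L^{(v)}$ be defined from $H^{(v)}$ as $L$ is from $H$. By (A.2), $L-L^{(v)}=\phi(Y_v)$ with $\phi(y)=\log(-z-y)$. The branch is correct because $-z-Y_v$ lies in the lower half-plane, both sides are analytic in $z$, and their difference vanishes as $z\to i\infty$. We have
$$|\phi(Y_v)|\lesssim\log n,\qquad m\phi'(m)=\frac m{z+m}=-m^2 .$$
Moreover, $\Theta_A-\theta(x^v)$ is a function of $H^{(v)}$.

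By Proposition A.2 and (A.3), outside an event of probability $O(r_{\ell_*}\log n)$ the matrix $\Gamma^v$ is regular and $n^{-1}\sum_u|\Gamma^v_{uu}-m|\le2\epsilon$. Lemma A.1 (2) with $w=m$ and (A.1) now give, as before,
$$\operatorname{Var}[L+m^2\Theta_A]\le C_\kappa\epsilon\sigma^2+o(\sigma^2).$$
Let $\epsilon\to0$. $\square$

## Appendix B. Proof of Proposition A.2

Let $\delta=\frac1{200}$. Choose $c_0=c_0(\kappa)\le\frac19$ such that $\operatorname{Im}m_j\ge4c_0$ at all admissible points. We may assume $\epsilon\le\delta c_0$. Let $\mathcal I(z)$ be the event that at most $\delta n$ vertices have $\operatorname{Im}G_{vv}(z)<c_0$. In Steps 1–3 we show that
$$\mathbb P\big(\mathcal I(z)\text{ holds, but one of (a), (b), (c) fails at }z\big)\lesssim r_\ell .\tag{B.1}$$

**Step 1: Proof of (a).** By (A.3), at most $2n/(c_0\ell)=o(n)$ diagonal entries of $G$ change by more than $c_0/2$ when $v$ is deleted. So on $\mathcal I(z)$, at least $(1-2\delta)n$ diagonal entries of $\operatorname{Im}\Gamma^v$ are at least $c_0/2$. This last property is independent of $x^v$. Also $0\preceq\operatorname{Im}\Gamma^v\preceq\frac n\ell I$, and $|G_{vv}|\le1/\operatorname{Im}Y_v$.

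Lemma D.1 therefore gives $K_0=K_0(\kappa)$ such that
$$\mathbb P\big(\mathcal I(z),\ |G_{vv}|>K_0\big)\le\begin{cases}n^{-0.97}&d\le\log^2n,\\ e^{-c\log^2n}&d>\log^2n.\end{cases}$$
Now use Markov's inequality in the first case and a union bound in the second. It follows that (a) holds with constant $K_0$ on $\mathcal I(z)$, outside an event of probability $O(r_\ell)$.

**Step 2: (a) and $\mathcal D$ imply (c).** Condition (Q2) follows from (a), (A.3) and $\|G\|\le n/\ell$. It gives $\sum_u|\Gamma^v_{uu}|\lesssim n$, so (Q1) follows from the Ward identity for $G^{(v)}$.

For (Q3), let $v\in V_j$, $U=V_{3-j}\setminus\{v\}$, $U'=V_j\setminus\{v\}$, and $d'=p|U'|\asymp d$. On $\mathcal D$,
$$\sqrt D\,H^{(v)}\mathbf 1_{U'}=d'\mathbf 1_U+\zeta,\qquad\|\zeta\|\lesssim\sqrt{nd}\log^2n .$$
Put $y=z\sqrt D\,\mathbf 1_{U'}-\zeta$, which satisfies the same norm bound. Then
$$d'G^{(v)}\mathbf 1_U=\sqrt D\,\mathbf 1_{U'}+G^{(v)}y .$$
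Taking norms gives $\|G^{(v)}\mathbf 1_U\|\lesssim n\log^2n/(\sqrt p\,\ell)$. Multiplying on the left by $\mathbf 1_U^\top$ and using the symmetry of $G^{(v)}$ gives
$$|\mathbf 1^\top\Gamma^v\mathbf 1|\lesssim\frac n{\sqrt d}+\frac{\|y\|}{d}\|G^{(v)}\mathbf 1_U\|\lesssim\frac n{\sqrt d}+\frac{n\log^4n}{p\ell}.$$
Since $n^{1/10}\le\ell\le2n$, these bounds imply (Q3). This fixes $K=K(\kappa)\ge K_0$.

**Step 3: Proof of (b).** Fix a small $\epsilon'>0$, and put $s_j=n^{-1}\sum_{v\in V_j}G_{vv}$. Consider the vertices $v$ for which $\Gamma^v$ is $K$-regular and $|Y_v-n^{-1}\operatorname{tr}\Gamma^v|>\epsilon'$. By Lemma A.1 (1) and Markov's inequality, there are at most $\epsilon'n$ of them, outside an event of probability $O(r_\ell)$.

Assume this, together with $\mathcal I(z)$, (a) and (c). By (A.3), all but $\epsilon'n$ vertices $v\in V_j$ have $|Y_v-s_{3-j}|\le2\epsilon'$. Moreover, $\mathcal I(z)$ gives $\operatorname{Im}s_j\ge c_0/2$, and (a) gives $|s_j|\le K+1$. Use (A.2) for these vertices and (a) for the others. The $b_n$ exceptional vertices contribute $O(b_n/\ell)=o(1)$, so
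$$\frac1n\sum_{v\in V_j}\Big|G_{vv}+\frac1{z+s_{3-j}}\Big|\le C_\kappa\epsilon'.$$
Consequently,
$$\frac1n\sum_{v\in V_j}|G_{vv}-s_j|=O_\kappa(\epsilon'),\qquad 1+s_1(z+s_2)=O_\kappa(\epsilon').\tag{B.2}$$

In the symmetric model, the second relation reads $(s_1-m)(s_1-1/m)=O_\kappa(\epsilon')$. Since $\operatorname{Im}(1/m)<0$, the second factor has modulus at least $c_0/2$.

In the bipartite model, $s_j=i\hat g_j$ with $\hat g_j>0$. The matrices $B_{[k]}^\top B_{[k]}$ and $B_{[k]}B_{[k]}^\top$ have the same nonzero eigenvalues, so $\hat g_2=\hat g_1+k/\ell$ exactly. Comparing (B.2) with (A.4) gives
$$(\hat g_1-g_1)(\hat g_1+g_1+\eta+k/\ell)=O_\kappa(\epsilon').$$

In both models, $s_j=m_j+O_\kappa(\epsilon')$. For small $\epsilon'$ this proves (b), and hence (B.1).

**Step 4: Induction on scales.** Suppose $\eta\in[1,2]$ and $v$ has degree at most $2d$. Jensen's inequality for the spectral measure at $v$ gives
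$$\operatorname{Im}G_{vv}\ge\frac{\eta}{(H^2)_{vv}+E^2+\eta^2}\ge\frac19 .$$
By the Chernoff and Markov inequalities, $\mathcal I(z)$ therefore fails with probability $O(e^{-cd})$ for such $\eta$.

Next, $\operatorname{Im}G_{vv}(E+i\eta)\ge\frac12\operatorname{Im}G_{vv}(E+2i\eta)$. Since $\epsilon\le\delta c_0$, property (b) at $E+2i\eta$ implies $\mathcal I(E+i\eta)$. Now apply (B.1) at the $O(\log n)$ admissible points $E+i2^a\eta$, $a\ge0$, starting from the highest. $\square$

## Appendix C. Proofs from Section 2

A central limit theorem about some deterministic centering implies the same theorem about a median. So we write "const" for deterministic quantities that may depend on $n$.

If $d\le n^{1/4}$, then $\sigma\ge\frac12n^{3/8}$, so $\ell_*/\sigma\lesssim n^{-1/32}$. Thus
$$\ell_*\log n\ll\sigma\qquad\text{when }d\le n^{1/4}.\tag{C.1}$$

### C.1. Proof of the Limit Law in Theorem 2.1

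Let $x_k$ be row $n-k+1$ of $B$. Let $\mathcal F_k$ be the $\sigma$-field generated by $B_{[k]}$, and put
$$W_k=\frac{x_k^\top\Pi_kx_k}{pqk}.$$
On the event in (I), the regularization $n^{-6}$ in Theorem 3.1 (1) changes the log-determinant by at most $1/n$. That theorem and the base-times-height formula give
$$2\log|\det B|=\text{const}+\Theta_B+\sum_{k=1}^{\ell_*}\log W_k+o_P(\sigma).\tag{C.2}$$
Here $\Theta_B=\sum_{k>\ell_*}\theta(x_k)$ is a sum of independent centered variables, with
$$\operatorname{Var}\Theta_B=(n-\ell_*)\frac{(q-p)^2}{D}=\frac1p+o(\sigma^2),\qquad\sum_{k>\ell_*}\mathbb E\,\theta(x_k)^4\lesssim\frac n{d^2}\ll\sigma^4 .\tag{C.3}$$

On the event in (I), we have $n^{-4}\le x_k^\top\Pi_kx_k\le n$ for all $k$. If $d\le n^{1/4}$, the sum in (C.2) is therefore $o(\sigma)$ by (C.1). Since then $1/p\sim4\sigma^2$, Lyapunov's theorem finishes the proof. From now on, assume $d>n^{1/4}$.

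**Step 1: Good events.** Put
$$k_0=\lfloor\log\log n\rfloor,\qquad h_k=\frac{\max(k,n^{1/8})}{kd},\qquad\nu_k=\frac pq\|\Pi_k\mathbf 1\|^2 .$$
We have $\ell_*/d\le4\sigma^{1/4}\lesssim n^{3/32}$. Hence, for $k\le\ell_*$,
$$h_k\le n^{-1/8},\qquad\sum_kh_k\lesssim\sigma^{1/4},\qquad\sum_kh_k^2\to0,\qquad\max_kkh_k^2\to0 .\tag{C.4}$$
With $K=K(1)$ from Proposition A.2, let $\mathcal G_k\in\mathcal F_k$ be the event that
$$\operatorname{rank}\Pi_k=k,\qquad\max_u(\Pi_k)_{uu}\le2Kpkh_k,\qquad\nu_k\le\sqrt{k_0}.$$
With high probability, $\mathcal G_k$ holds for all $k\le\ell_*$, for the following reasons.

- The rank condition follows from (I).
- For each power of two $k'\in[n^{1/8},2\ell_*]$, apply Proposition A.2 (a) with $k=\ell=k'$. As $b_n=0$, (A.5) gives $(\Pi_{k'})_{uu}\le Kk'/n$ for all $u$. Then use $\Pi_k\preceq\Pi_{k'}$ for $k\le k'$.
- Since $\Pi_kB_{[k]}^\top=0$, we have $(n-k)p\|\Pi_k\mathbf 1\|\le\|B_{[k]}^\top\mathbf 1-(n-k)p\mathbf 1\|$. So $\mathbb E\nu_{\ell_*}\le n/(n-\ell_*)\le2$. Also $\nu_k\le\nu_{\ell_*}$ for $k\le\ell_*$.

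**Step 2: Moments.** In Steps 2–4 we condition on $\mathcal F_k$ and work on $\mathcal G_k$. We write $\mathbb E_k$ and $\mathbb P_k$ for the conditional expectation and probability, and drop the index from $\Pi,\nu,h$.

Let $y=\bar x_k/\sqrt{pq}$. Let $\mathbf e$ be a unit vector in the range of $\Pi$ with $p\Pi\mathbf 1=\sqrt{pq\nu}\,\mathbf e$. Then $W_k=1+\nu/k+\xi_k$, where
$$\xi_k=\frac1k\sum_{u\ne w}\Pi_{uw}y_uy_w+\frac1k\sum_u\Pi_{uu}(y_u^2-1)+\frac{2\sqrt\nu}k\langle\mathbf e,y\rangle .$$
We claim that for $k>k_0$,
$$\mathbb E_k\xi_k=0,\qquad\mathbb E_k\xi_k^2=\frac2k+O(h+k^{-3/2}),\qquad\mathbb E_k\xi_k^4\lesssim k^{-2}+h^2 .\tag{C.5}$$

Note that $\mathbb Ey_u^4\lesssim1/p$ and $\sum_u\Pi_{uu}^2\lesssim pk^2h$. Also $|\Pi_{uw}|$ and $\mathbf e_u^2$ are at most $\max_u\Pi_{uu}\lesssim pkh$. The first term of $\xi_k$ has variance $2/k+O(h)$ and is orthogonal to the other two. Those have variances $O(h)$ and $4\nu/k^2$. This gives the second moment.

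By decoupling and two applications of Rosenthal's inequality, the fourth moment of the first term is at most a constant times
$$k^{-4}\Big[\Big(\sum_{u,w}\Pi_{uw}^2\Big)^2+\frac1p\sum_u\Pi_{uu}^2+\frac1{p^2}\sum_{u,w}\Pi_{uw}^4\Big]\lesssim k^{-2}+h^2 .$$
The second term has independent summands of size $O(h)$, so its fourth moment is $O(h^2)$. Finally, $\mathbb E_k\langle\mathbf e,y\rangle^4\lesssim1+kh$, so the third term has fourth moment $O(k^{-2})$. This proves (C.5).

**Step 3: The drift caused by the nonzero mean.** Put $T=(\langle\mathbf e,y\rangle+\sqrt\nu)^2$. The range of $\Pi_{k-1}$ is the orthogonal complement of $\Pi x_k$ in the range of $\Pi$. Hence, when $W_k>0$, we have $\nu_k-\nu_{k-1}=\nu_kT/(kW_k)$. If $W_k=0$, then $T=0$. In either case,
$$\nu_k-\nu_{k-1}\ge\frac{\nu_k}{2k}\,T\,\mathbf 1\{W_k\le2\}.$$

For $k>k_0$ we have $\mathbb E_kT\ge1$, $\mathbb E_kT^2\lesssim k_0+kh$, and $\mathbb P_k(W_k>2)\lesssim k^{-2}+h^2$. By the Cauchy–Schwarz inequality and (C.4), $\mathbb E_k[T;W_k>2]=o(1)$ uniformly in $k$. So $\mathbb E_k(\nu_k-\nu_{k-1})\ge\nu_k/(4k)$. The differences $\nu_k-\nu_{k-1}$ are always nonnegative, and telescoping gives
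$$\mathbb E\sum_{k_0<k\le\ell_*}\frac{\nu_k}k\mathbf 1_{\mathcal G_k}\le4\,\mathbb E\nu_{\ell_*}\le8 .\tag{C.6}$$

**Step 4: The last $k_0$ rows.** Let $k\le k_0$. Markov's inequality gives $\mathbb P_k(W_k>k_0^5)\lesssim k_0^{-4}$. Since $kW_k\ge T$, the Berry–Esseen theorem gives
$$\mathbb P_k(W_k<k_0^{-5})\le\mathbb P_k\big(|\langle\mathbf e,y\rangle+\sqrt\nu|\le k_0^{-2}\big)\lesssim k_0^{-2}+\frac{\|\mathbf e\|_\infty}{\sqrt p}\lesssim k_0^{-2}+n^{-1/16}.$$
Thus, with high probability, $\sum_{k\le k_0}|\log W_k|\le5k_0\log k_0\ll\sigma$.

**Step 5: Conclusion.** Put $\tilde\xi_k=\xi_k\mathbf 1_{\mathcal G_k}$, and let sums run over $k_0<k\le\ell_*$. By (C.4) and (C.5), $\sum\mathbb E\tilde\xi_k^4\to0$ and $\sum\mathbb E|\tilde\xi_k|^3\lesssim\sigma^{1/4}$. It follows that $\max_k|\tilde\xi_k|\to0$ in probability, and that
$$\sum\tilde\xi_k^2=\sum\mathbb E_k\tilde\xi_k^2+o_P(1)=\sum\frac2k+O_P(\sigma^{1/4}).$$
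With high probability, for all these $k$,
$$\log W_k=\tilde\xi_k-\tfrac12\tilde\xi_k^2+O\big(|\tilde\xi_k|^3+\nu_k/k\big).$$
Combining this with (C.2), (C.6) and Step 4,
$$2\log|\det B|=\text{const}+\Theta_B+\sum\tilde\xi_k+o_P(\sigma).$$

The variable $\Theta_B+\sum\tilde\xi_k$ is the final value of a martingale as the rows are revealed in order. Since $\log(\ell_*/k_0)=\log n+o(\sigma^2)$, its conditional variances add up to
$$\frac1p+2\log n+o_P(\sigma^2)=(4+o_P(1))\sigma^2 .$$
By (C.3) and (C.5), the fourth moments of its increments add up to $o(\sigma^4)$. The martingale central limit theorem completes the proof. $\square$

### C.2. Proof of the Limit Law in Theorem 2.2

We first record three facts. They hold in the symmetric model and in the bipartite model with $k=0$. In either model, let $\lambda_i$ and $L$ refer to $H$, and let $s(z)$ be the normalized trace of $G(z)$.

First, let $E+i\eta$ be admissible. Apply Proposition A.2 (b) at the admissible points $E+i2^a\eta$, $a\ge0$. Since $y\operatorname{Im}s(E+iy)$ increases in $y$ and is at most $1$, with high probability
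$$\operatorname{Im}s(E+iy)\le4\qquad\text{for all }y\ge\eta .\tag{C.7}$$
Second, on the event in (I) all $|\lambda_i|\ge n^{-3}$. For $\eta\le1$ this gives
$$0\le\operatorname{Re}L(i\eta)-\log|\det H|=\frac12\sum_i\log\Big(1+\frac{\eta^2}{\lambda_i^2}\Big)\lesssim\log n\sum_i\frac{\eta^2}{\lambda_i^2+\eta^2}\lesssim n\eta\operatorname{Im}s(i\eta)\log n .\tag{C.8}$$
Third,
$$\frac{\mathrm d}{\mathrm d\eta}\operatorname{Re}L(i\eta)=|V_1\cup V_2|\operatorname{Im}s(i\eta).\tag{C.9}$$

Now consider the symmetric model with $p\le n^{-\varepsilon}$, so that $\sigma\asymp p^{-1/2}$. Let $\eta_*=\ell_*/n$. Since $-m(i\eta_*)^2\to1$, Theorem 3.1 (2) gives
$$\operatorname{Re}L(i\eta_*)=\text{const}+\frac{X_A}{np}+o_P(\sigma).$$
Also $\sqrt{2p}\,X_A/(np)\xrightarrow{D}\mathcal N(0,1)$. So it suffices to show that
$$\operatorname{Re}L(i\eta_*)-\log|\det H|=\text{const}+o_P(\sigma).$$

For $d\le n^{1/4}$, this follows from (C.1), (C.7) and (C.8).

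For $d>n^{1/4}$, put $\eta_0=\sqrt\sigma/n\le\eta_*$. The matrix $\mathbb EA+pI$ has rank one, so interlacing gives $s(i\eta)=s_0(i\eta+p/\sqrt D)+O(\frac1{n\eta})$. Apply (II) with $\delta=\varepsilon/8$. By (C.9), with high probability $\operatorname{Re}L(i\eta_*)-\operatorname{Re}L(i\eta_0)$ differs from a deterministic quantity by
$$O\Big(n^\delta\Big(\frac{\ell_*}d+\log n\Big)\Big)=O\big(n^\delta(\sigma^{1/4}+\log n)\big)=o(\sigma).$$
Result (II) also gives $\operatorname{Im}s(i\eta_0)\le2$. So (C.8) at $\eta_0$ is $O(\sqrt\sigma\log n)=o(\sigma)$. $\square$

### C.3. Proof of Theorem 2.3

Here again $\sigma\asymp p^{-1/2}$. Define
$$N(E)=\#\{i:\lambda_i\le E\},\qquad\tilde N(E)=-\frac1\pi\operatorname{Im}L(E+i\eta_*).$$
The function $\mathbb E\tilde N$ increases continuously from $0$ to $n$. Define $E_n$ by $\mathbb E\tilde N(E_n)=j$. The semicircle law gives $E_n\to\gamma$.

By (C.7), with high probability at most $8ny$ eigenvalues lie within distance $y$ of $E_n$, for every $y\ge\eta_*$. A dyadic summation and (C.1) give
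$$|N(E_n)-\tilde N(E_n)|\lesssim\sum_i\min\Big(1,\frac{\eta_*}{|\lambda_i-E_n|}\Big)\lesssim\ell_*\log n\ll\sigma .$$
From $m^2=-1-zm$ we get $\operatorname{Im}[m(E_n+i\eta_*)^2]\to-\pi\gamma\rho(\gamma)$. Theorem 3.1 (2) therefore yields
$$N(E_n)=j-\gamma\rho(\gamma)\Theta_A+o_P(\sigma).$$

Consider the measure $\sigma^{-1}\sum_i\delta_{n(\lambda_i-E_n)/\sigma}$. Its integral against $y\mapsto b/((y-a)^2+b^2)$ equals $\operatorname{Im}s(E_n+(a+ib)\sigma/n)$. By Proposition A.2 (b), this tends to $\pi\rho(\gamma)$ in probability for all fixed $a\in\mathbb R$ and $b>0$. By uniqueness in the Herglotz representation, the measure converges vaguely, in probability, to $\rho(\gamma)$ times Lebesgue measure. Hence, for each fixed $t$,
$$\frac{N(E_n+t\sigma/n)-j}{\sigma}=\rho(\gamma)\Big(t-\frac{\gamma\Theta_A}\sigma\Big)+o_P(1).$$
The left side is monotone in $t$, and $\Theta_A/\sigma$ is tight. Since $\lambda_j\le E$ exactly when $N(E)\ge j$, it follows that $n(\lambda_j-E_n)=\gamma\Theta_A+o_P(\sigma)$. $\square$

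### C.4. First-Order Asymptotics of the Medians

Use the symmetric model for $A$, and the bipartite model with $k=0$ for $B$. Apply (C.7) and (C.8) at height $n^{-1/2}$, and integrate (C.9). For each fixed $\eta\in(0,1)$, with high probability,
$$0\le\operatorname{Re}L(i\eta)-\log|\det H|\le8n\eta+o(n).$$
By Proposition A.2 (b), $s(iy)\to m(iy)$ in probability for every $y\in(0,2]$. So the empirical spectral measure of $H$ converges to $\rho$. Its second moment is bounded in expectation. Therefore
$$\frac{\operatorname{Re}L(i\eta)}{|V_1\cup V_2|}\xrightarrow{P}\int\log|x-i\eta|\,\rho(x)\,\mathrm dx .$$
The integral tends to $-\frac12$ as $\eta\to0$. In the symmetric model $|\det H|=D^{-n/2}|\det A|$, and in the bipartite model $|\det H|=D^{-n}|\det B|^2$. This gives the stated formulas for $\mu_n'$ and $\mu_n$. $\square$

## Appendix D. Additional Technical Results

### D.1. Proof of Lemma A.1

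Let $\tilde\Gamma_u$ be the nearest point to $\Gamma_{uu}$ in the disc of radius $K$ about $0$. Since $\bar x_u^2=pq+(q-p)\bar x_u$, we can write
$$Y=\tau+S+R,\qquad S=\frac{q-p}D\sum_u\tilde\Gamma_u\bar x_u,\qquad R=R_1+R_2+R_3+R_4,$$
where
$$R_1=\frac{q-p}D\sum_u(\Gamma_{uu}-\tilde\Gamma_u)\bar x_u,\qquad R_2=\frac1D\sum_{u\ne u'}\Gamma_{uu'}\bar x_u\bar x_{u'},$$
$$R_3=\frac{2p}D\bar x^\top\Gamma\mathbf 1,\qquad R_4=\frac{p^2}D\mathbf 1^\top\Gamma\mathbf 1 .$$

The sum $S$ has variance $O(1/d)$ and summands of size $O(1/d)$. Thus $\mathbb E|S|^4\lesssim d^{-2}$, and Bernstein's inequality gives $\mathbb P(|S|>\epsilon)\lesssim e^{-cd}$. Conditions (Q1)–(Q3) give
$$\mathbb E|R_1|\lesssim\frac{b_n+1}\ell,\qquad\mathbb E|R_2|^2+\mathbb E|R_3|^2+|R_4|^2\lesssim\frac1\ell .$$
Hence
$$\mathbb E\min(|R|^2,1)\lesssim\frac{b_n+1}\ell\lesssim\frac1\ell+r_\ell .\tag{D.1}$$
The first inequality in (D.1) gives $\mathbb P(|R|>\epsilon)\lesssim r_\ell$, unless $p^2\ell\ge\log^2n$.

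In that remaining case $b_n=0$, and deterministically $|R_1|\lesssim1/(p\ell)\to0$ and $R_4\to0$. The Hanson–Wright inequality [20] and (Q1) give
$$\mathbb P(|R_2|>\epsilon/3)\le4\exp\Big(-c\min\Big(\frac{D^2}{\|\Gamma\|_F^2},\frac D{\|\Gamma\|}\Big)\Big)\le4e^{-cp^2\ell}.$$
Hoeffding's inequality and (Q3) give $\mathbb P(|R_3|>\epsilon/3)\le4e^{-cp\ell}$. So in all cases,
$$\mathbb P(|S|>\epsilon)+\mathbb P(|R|>\epsilon)\lesssim r_\ell .\tag{D.2}$$
This proves part (1).

For part (2), note that $|\tau-w|\le2\epsilon$. On the event that $|S|,|R|\le\frac1{8K}$, Taylor's theorem and Cauchy's estimates give
$$|\phi(Y)-\phi(\tau)-\phi'(\tau)S|\le C_K\big(|S|^2+|R|\big).$$
Off this event, the left side is at most $C_K(\log n+|S|^2)$. By (D.1) and (D.2),
$$\mathbb E|\phi(Y)-\phi(\tau)-\phi'(\tau)S|^2\le C_K\big(d^{-2}+\ell^{-1}+r_\ell\log^2n\big).$$
Finally, $|\tilde\Gamma_u-w|\le\min(2K,|\Gamma_{uu}-w|)$, so
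$$\mathbb E\big|\phi'(\tau)S-w\phi'(w)\theta(x)\big|^2\le\frac1{nD}\sum_u\big|\phi'(\tau)\tilde\Gamma_u-\phi'(w)w\big|^2\le\frac{C_K\epsilon}d .$$
The last two bounds prove part (2). $\square$

### D.2. A Small Ball Estimate

**Lemma D.1.** *Fix $a>0$ and let $\delta=\frac1{200}$. Let $M$ be a real symmetric matrix of size at most $n$, with $0\preceq M\preceq\frac n\ell I$ for some $\ell\ge n^{1/10}$. Suppose at least $(1-2\delta)n$ diagonal entries of $M$ are at least $a$. Then there is $c_1=c_1(a)>0$ such that, for a vector $x$ of independent Bernoulli$(p)$ variables,*
$$\mathbb P\big(x^\top Mx\le c_1D\big)\le2\exp\big(-0.975\,q\min(d,\log^2n)\big).$$

The constant in the exponent is close to one, and this is what lets the argument reach the threshold $d=\log n$.

*Proof.* Let $g=M^{1/2}Z$, where $Z$ is a standard Gaussian vector. Since $|q+pe^{i\vartheta}|\le e^{-pq(1-\cos\vartheta)}$, for every $\beta>0$,
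$$\mathbb E\,e^{-\beta x^\top Mx/2}=\mathbb E\prod_u\big(q+pe^{i\sqrt\beta g_u}\big)\le\mathbb E\,e^{-D\Phi},\qquad\Phi=\frac2n\sum_u\sin^2\frac{\sqrt\beta\,g_u}2 .$$
Choose $\beta_0$ with $e^{-\beta_0a/2}=\delta$. For $\beta\le\beta_0$, concavity gives
$$\mathbb E\Phi\ge(1-2\delta)\big(1-e^{-\beta a/2}\big)\ge(1-3\delta)\frac\beta{\beta_0}.$$

As a function of $Z$, $\sqrt\Phi$ is Lipschitz with constant $\sqrt{\beta/(2\ell)}$. Its variance is therefore $o(\mathbb E\Phi)$, so $\mathbb E\sqrt\Phi\sim\sqrt{\mathbb E\Phi}$. Gaussian concentration now gives, uniformly in $\beta\le\beta_0$,
$$\mathbb P\Big(\Phi\le(1-4\delta)\frac\beta{\beta_0}\Big)\le e^{-c\ell}.$$

Take $c_1=2\delta/\beta_0$. By Markov's inequality,
$$\mathbb P\big(x^\top Mx\le c_1D\big)\le e^{\delta D\beta/\beta_0}\Big(e^{-(1-4\delta)D\beta/\beta_0}+e^{-c\ell}\Big).$$
Choose $\beta=\beta_0\min(1,d^{-1}\log^2n)$. Then $D\beta/\beta_0=q\min(d,\log^2n)\ll\ell$, and the lemma follows. $\square$
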